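\documentclass[letterpaper]{article}

\usepackage{amsmath,amsthm,amssymb,mathrsfs,titlesec}
\usepackage[margin=1in]{geometry}

\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{1em}{}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
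\numberwithin{equation}{subsection}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Nilp}{Nilp}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Hecke eigensheaves have nilpotent singular support\\ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Laumon predicted that the singular support of a Hecke eigensheaf lies in the global nilpotent cone. Arinkin, Gaitsgory, Kazhdan, Raskin, Rozenblyum and Varshavsky proved this under hypotheses on the characteristic which exclude the bad primes. We prove it for every reductive group in every characteristic, allowing arbitrary ramification and both $\ell$-adic and modular coefficients. The main tool is an Euler class formula which detects the vanishing cycles of an integral transform along a critical locus of any dimension.
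\end{abstract}

\section{Introduction}

\subsection{} \label{setup} Throughout, $k$ is an algebraically closed field of characteristic $p \geq 0$, and $X$ is a smooth, projective, connected curve over $k$. Sheaves have coefficients in a field $\Lambda$, which is either finite of characteristic $\ell$ or algebraic over $\mathbb{Q}_\ell$, for a prime $\ell \neq p$. We denote by $G$ a connected reductive group over $k$, with maximal torus $T$, Weyl group $W$ and coweight lattice $\XX$.

To allow ramification, we take a smooth affine group scheme $\sG$ over $X$, a nonempty curve $C$ \'etale over $X$, and an isomorphism $\sG|_C \cong G \times C$. The unramified case is $\sG = G \times X$ and $C = X$. Other choices give level structures of any depth and nonsplit forms of $G$.

\subsection{} Laumon conjectured that Hecke eigensheaves have singular support in the global nilpotent cone $\Nilp$ (\cite{L}, Conjecture 6.3.1). This condition now defines the automorphic side of the $\ell$-adic geometric Langlands correspondence. The conjecture was proved in Theorems 14.4.3 and 14.4.4 of \cite{AGKRRV}, subject to the assumptions on $p$ in Section 14.4.1 of that paper. These ask for a suitable nondegenerate invariant form on $\fg$, and for centralizers of semisimple elements of $\fg$ to be Levi subgroups. The latter fails at bad primes. The recent work \cite{GR}, \cite{O1} on the correspondence in positive characteristic inherits these assumptions, and the ramified eigensheaves with nilpotent singular support in \cite{O2} are also obtained under Lie-theoretic restrictions on $p$.

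We show that no assumption on $p$ is needed. Our main result, Theorem \ref{main}, says that a sheaf on $\Bun_{\sG}$ has singular support in $\Nilp$ as soon as its Hecke transforms, which are sheaves on $\Bun_{\sG} \times C$, are built from external products. In particular this holds for every Hecke eigensheaf, whatever $G$, $\sG$, $p$ and $\Lambda$ may be.

We do not treat the converse implication, or the separate assumption in Appendix D of \cite{AGKRRV} which controls the dimension of $\Nilp$. That dimension really does depend on $p$. For $G = \mathrm{SL}_2$ and $p=2$ an element of $\fg^* = \mathfrak{gl}_2/k$ is nilpotent whenever its trace vanishes, so $\Nilp$ is more than half-dimensional in genus at least two.

\subsection{} Here is the difficulty at bad primes. A Hecke modification which preserves a Higgs field determines a covector $\xi$ on the curve. It was computed by Nadler and Yun \cite{NY}, who used its vanishing for nilpotent fields. Given a non-nilpotent field in the singular support of a sheaf, the proof in \cite{AGKRRV} finds an \emph{isolated} modification with $\xi \neq 0$, and shows that it contributes to the singular support of a Hecke transform. Such a modification need not exist. In type $E_8$ with $p = 5$, for example, there is a semisimple element whose centralizer has type $A_4 \times A_4$. The modifications preserving it form the affine Grassmannian of this centralizer, which has no isolated points.

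We work instead with whole connected components. We replace Hecke correspondences by their Bott--Samelson resolutions, so that both projections are smooth and projective. Then we compose a correspondence with its transpose, as one does to invert the Radon transform (compare \cite{B}). In Section \ref{eulersec} we prove that a component of the critical locus contributes to the vanishing cycles of this composition whenever its localized Euler number is nonzero. In Section \ref{localsec} we compute these numbers by torus localization, and find a contributing component with $\xi \neq 0$. Section \ref{mainsec} shows that the Hecke property forbids such a component.

\section{Vanishing cycles and Euler classes} \label{eulersec}

\subsection{} \label{vc} For a scheme $S$ of finite type over $k$, let $\Shv(S)$ be the ind-completion of the bounded constructible derived category. This extends to Artin stacks by descent. All functors are derived, and are extended from constructible complexes so as to preserve colimits. An object is \emph{supported} on a closed subset if its restriction to the complement is zero. We abbreviate $(d)[2d]$ to $\langle d \rangle$.

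For a function $g : S \to \A^1$, write $\Phi_g$ for vanishing cycles along $g = 0$. We use the following standard properties (see \cite{SGA} and Section 4 of \cite{I}).
\begin{enumerate}
\item[(a)] For any $h : S' \to S$ there is a base change map $h^*\Phi_g \to \Phi_{gh}h^*$. It is transitive in $h$, and is an isomorphism when $h$ is smooth. Vanishing cycles commute with proper direct images, compatibly with base change, and with cup product by cohomology classes of $S$.
\item[(b)] If $g$ is viewed as a function on $S \times S'$, then $\Phi_g(\sF) \boxtimes \sF' \to \Phi_g(\sF \boxtimes \sF')$ is an isomorphism.
\item[(c)] If $m : S \to \sB$ is a map to an Artin stack, then $\Phi_g(m^*\sF)$ vanishes on the open set where $(m,g) : S \to \sB \times \A^1$ is smooth. This follows from (a) and (b).
\item[(d)] The functor $\Phi_g[-1]$ is exact for the perverse t-structure.
\end{enumerate}

Let $s$ be a section of a rank $d$ vector bundle on a variety $Y$, with zero locus $Z$. Its \emph{localized Euler class} \[ e(s) \in H^{2d}_Z(Y,\Z_\ell(d)) \] is the pullback along $s$ of the class of the zero section. It commutes with base change, and becomes the top Chern class when supports are forgotten. Suppose that $Y$ is smooth and projective of dimension $d$, and that $Z' \subset Z$ is open and closed. Then we write $n(Z') \in \Z_\ell$ for the degree of the component of $e(s)$ on $Z'$. We use the same notation for the images of $e(s)$ and $n(Z')$ under $\Z_\ell \to \Lambda$.

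\subsection{} \label{frames} For the rest of this section we fix a smooth Artin stack $\sB$, an object $\sF \in \Shv(\sB)$, a smooth map $u : U \to \sB$ from an affine variety, a function $f$ on $U$, and a point $y \in U(k)$ with $f(y) = 0$. We assume that \[ \phi := \Phi_f(u^*\sF)_y \neq 0. \] By (c), the map $(u,f)$ is not smooth at $y$. Hence $df_y = u^*A$ for a unique $A \in T^*_{u(y)}\sB$. After shifting $\sF$, we can choose maps $\Lambda \to \phi \to \Lambda$ whose composition is the identity.

\begin{definition}
A \emph{frame} of codimension $d$ consists of a smooth quasi-projective scheme $V$, a smooth closed subscheme $\delta : S \to V$ of pure codimension $d$, a smooth map $r : S \to U$, a function $g$ on $V$ with $g\delta = fr$, and a map $m : V \to \sB$ with an isomorphism $m\delta \cong ur$. We require $Y := r^{-1}(y)$ to be nonempty and connected.
\end{definition}

Given a frame, let $N$ be the restriction to $Y$ of the normal bundle of $S$. The section $m^*A - dg$ of $T^*V|_Y$ vanishes on the tangent spaces of $S$, so it is a section \[ s \in \Gamma(Y,N^\vee). \] Let $Z$ be its zero locus.

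We claim that $\sK := \Phi_g(m^*\sF)|_Y$ is supported on $Z$. The map $m$ is smooth along $S$, because $m\delta$ is smooth. So if $(m,g)$ fails to be smooth at $z \in Y$, then $dg_z = m^*A'$ for some covector $A'$. Restricting to $S$ gives $A' = A$, that is, $z \in Z$. The claim now follows from (c).

Consider the Gysin and restriction maps
\begin{equation} \label{gysin}
\delta_*\Lambda_S \longrightarrow \Lambda_V\langle d \rangle \longrightarrow \delta_*\Lambda_S\langle d \rangle.
\end{equation}
Their composition is the top Chern class of the normal bundle. Tensor (\ref{gysin}) with $m^*\sF$, apply $\Phi_g$, and restrict to $Y$. Since $\delta$ is proper and $r$ is smooth, the result has the form
\begin{equation} \label{diagram}
\phi_Y \longrightarrow \sK\langle d \rangle \longrightarrow \phi_Y\langle d \rangle,
\end{equation}
where $\phi_Y$ is the constant complex. Using $\Lambda \to \phi \to \Lambda$ we obtain maps $\Lambda_Y \to \sK\langle d \rangle \to \Lambda_Y\langle d \rangle$, whose composition is $c_d(N)$ by (a). Let $i : Z \to Y$ be the inclusion. Because $\sK$ is supported on $Z$, the second map lifts uniquely to $i_*i^!\Lambda_Y\langle d \rangle$. Composing this lift with the first map defines a class \[ c(V) \in H^{2d}_Z(Y,\Lambda(d)) \] whose image in $H^{2d}(Y,\Lambda(d))$ is $c_d(N)$.

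\subsection{} The class $c(V)$ turns out to be independent of the sheaf.

\begin{proposition} \label{euler}
For any frame of codimension $d$ we have $c(V) = (-1)^d e(s)$.
\end{proposition}

\begin{proof}
By a morphism of frames of codimension $d$ we mean a map $h : V_1 \to V_2$, compatible with the remaining data, such that $h^{-1}(S_2) = S_1$ as schemes. For such a map $h^*N_2 = N_1$ and $h^*s_2 = s_1$, and the diagram (\ref{gysin}) for $V_2$ pulls back to the one for $V_1$. Base change therefore maps the pullback of (\ref{diagram}) for $V_2$ to the diagram (\ref{diagram}) for $V_1$. By transitivity of base change, this map is the identity on the outer terms. It follows that \[ c(V_1) = h^*c(V_2), \qquad e(s_1) = h^*e(s_2). \] So the formula for $V_2$ implies the formula for $V_1$. We now treat four cases, in increasing generality.

First suppose that $c_d(N) \neq 0$ in $H^{2d}(Y,\Lambda(d))$, that $s$ is transverse to the zero section, and that $Z$ is connected. By purity $H^{2d}_Z(Y,\Lambda(d))$ is spanned by $e(s)$, so $c(V) = \kappa e(s)$ for some $\kappa \in \Lambda$. Forgetting supports gives $c_d(N) = \kappa c_d(N^\vee)$, whence $\kappa = (-1)^d$.

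Next suppose that $c_d(N) \neq 0$ and that $V$ is affine. Choose a finite-dimensional space $\Sigma$ of functions which generates the ideal of $S$. Make $V \times \Sigma$ into a frame, using the subscheme $S \times \Sigma$ and the function \[ (v,\sigma) \longmapsto g(v) + \sigma(v), \] and pulling back $r$ and $m$ from the first factor. The associated section over $Y \times \Sigma$ is $(z,\sigma) \mapsto s(z) - d\sigma_z$. For each $z \in Y$ the map $\Sigma \to N_z^\vee$ is surjective. Hence this section is transverse to the zero section, and its zero locus is an affine space bundle over $Y$. The first case applies to $V \times \Sigma$, and we pull back along $V \times \{0\} \to V \times \Sigma$.

Now suppose only that $c_d(N) \neq 0$. By Jouanolou's lemma (\cite{J}, Lemme 1.5), there is a torsor $h : \widetilde V \to V$ under a vector bundle such that $\widetilde V$ is affine. Pull back the frame along $h$. The second case applies to $\widetilde V$. This suffices, because $h^*$ is an isomorphism on the cohomology of $Y$, with or without supports.

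Finally, consider an arbitrary frame. We may assume $d > 0$, since $c_0(N) = 1$. Choose a hyperplane $L \subset \mathbb{P}^d$, and let $V'$ be the blow-up of $V \times \mathbb{P}^d$ along $S \times L$. The strict transform of $S \times \mathbb{P}^d$ is isomorphic to $S \times \mathbb{P}^d$. Together with the pullbacks of $r$, $g$ and $m$, it makes $V'$ into a frame. Its normal bundle along $Y \times \mathbb{P}^d$ is $N \boxtimes \mathscr{O}(-1)$. The top Chern class of this bundle is nonzero, as one sees by restricting to $\{z\} \times \mathbb{P}^d$. So the third case applies to $V'$. The inclusion of $V$ as the fiber over a point of $\mathbb{P}^d \setminus L$ is a morphism of frames, and we are done.
\end{proof}

\subsection{} \label{corr} We apply this to a correspondence. Let $\fp,\fq : \sH \to \sB$ be smooth projective morphisms, both of relative dimension $d$ and with nonempty connected fibers. Put $S = U \times_{\sB,\fp} \sH$, with projection $r : S \to U$, and keep the notation $\fq$ for the induced map $S \to \sB$. Let $Y = r^{-1}(y)$, which is the fiber of $\fp$ over $u(y)$. Let $T_{\fq}$ be the relative tangent bundle of $\fq : \sH \to \sB$. Restricting $\fp^*A$ to it gives a section \[ s \in \Gamma(Y,T_{\fq}^\vee), \] with zero locus $Z$.

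At a point of $Y \setminus Z$ the differential of $fr$ is nonzero along the fiber of $\fq : S \to \sB$. By (c), for any $\sF' \in \Shv(\sB)$ the object \[ \sN(\sF') := \Phi_{fr}(\fq^*\sF')|_Y \] is therefore supported on $Z$.

\begin{corollary} \label{nonvanishing}
Let $\sF' = \fq_*\fp^*\sF$ be the transform of $\sF$ by $\sH$. If $Z' \subset Z$ is open and closed and $n(Z') \neq 0$ in $\Lambda$, then $R\Gamma(Z',\sN(\sF')) \neq 0$.
\end{corollary}

\begin{proof}
Let $V = S \times_{\fq,\sB,\fq} \sH$. The first projection $\pi : V \to S$ is smooth and projective, and has a diagonal section $\delta$. Let $g = fr\pi$, and let $m$ be the second projection followed by $\fp$. These data form a frame of codimension $d$. The normal bundle of $\delta$ is $T_{\fq}$. Since $g$ is constant on the fibers of $\pi$, the section attached to this frame is the section $s$ just defined.

Proper base change gives $\fq^*\sF' = \pi_*m^*\sF$, and so $\sN(\sF') = (\pi_*\Phi_g(m^*\sF))|_Y$. Apply the natural transformation $\pi_* \to \pi_*\delta_*\delta^* = \delta^*$ to the map on vanishing cycles induced by the first arrow of (\ref{gysin}). It is an isomorphism on the source. Hence the first arrow of (\ref{diagram}) factors as \[ \phi_Y \longrightarrow \sN(\sF')\langle d \rangle \longrightarrow \sK\langle d \rangle. \] If $R\Gamma(Z',\sN(\sF')) = 0$, then the component of $\Lambda_Y \to \sK\langle d \rangle$ on $Z'$ is zero. So is the component of $c(V)$ on $Z'$, and Proposition \ref{euler} gives $n(Z') = 0$ in $\Lambda$.
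\end{proof}

\section{Euler numbers on Bott--Samelson varieties} \label{localsec}

\subsection{} We work with $\fg^*$ and never identify it with $\fg$. Embed $\ft^*$ in $\fg^*$ as the subspace of $T$-invariants. For $\nu \in \XX$ write $d\nu \in \ft = \XX \otimes k$ for its image. An element of $\fg^*$ is \emph{nilpotent} if its orbit closure contains $0$. Equivalently, all homogeneous invariants of positive degree vanish on it.

The next lemma is essentially in \cite{KW}. We give a proof to make clear that it has no exceptions.

\begin{lemma} \label{semisimple}
For $a \in \fg^*$, the set $\overline{Ga} \cap \ft^*$ is a single $W$-orbit. It is $\{0\}$ if and only if $a$ is nilpotent.
\end{lemma}

\begin{proof}
Let $B \supset T$ be a Borel subgroup, and $\mathfrak{n}$ the Lie algebra of its unipotent radical. The element $a$ defines a section of the bundle $G \times^B \mathfrak{n}^*$ on $G/B$. Since $\mathfrak{n}^*$ and $\fg/\mathfrak{b}$ have the same weights, the top Chern number of this bundle is the nonzero integer $|W|$. So the section has a zero, which means that some conjugate of $a$ vanishes on $\mathfrak{n}$. A regular cocharacter contracts this conjugate to an element of $\ft^*$.

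If $\chi \in \ft^*$, then $B\chi$ is an orbit of a unipotent group, hence closed. As $G/B$ is proper, $G\chi$ is closed as well. An orbit closure contains only one closed orbit, so any two elements $\chi$, $\chi'$ of $\overline{Ga} \cap \ft^*$ satisfy $\chi' = h\chi$ for some $h \in G$. The tori $T$ and $h^{-1}Th$ are then conjugate in the reduced stabilizer of $\chi$, which shows that $\chi' \in W\chi$. The last assertion is now clear.
\end{proof}

\subsection{} \label{bs} Let $LG$ and $L^+G$ be the loop and arc groups in a variable $t$, and let $\Gr = LG/L^+G$. Each point $v \in \XX \otimes \mathbb{R}$ determines a connected parahoric subgroup $K_v \subset LG$. We normalize these so that $K_\nu = t^\nu L^+G\, t^{-\nu}$ for $\nu \in \XX$.

For a nonzero $\lambda \in \XX$ we use a Bott--Samelson variety of the kind studied in \cite{GL}. Subdivide the segment from $0$ to $\lambda$ by points $0 = v_0, v_1, \dots, v_{n+1} = \lambda$, in such a way that $K_v$ is constant on each open interval $(v_i,v_{i+1})$. Call its value there $J_i$, and put $P_i = K_{v_i}$. Then $J_i \subset P_i \cap P_{i+1}$. Define \[ \mathbf{Y} = P_0 \times^{J_0} P_1 \times^{J_1} \cdots \times^{J_n} P_{n+1}, \qquad \mu : \mathbf{Y} \longrightarrow LG, \quad \mu(h_0,\dots,h_{n+1}) = h_0 \cdots h_{n+1}t^\lambda. \] The group $L^+G$ acts on the left through $P_0 = L^+G$, and on the right through $P_{n+1} = t^\lambda L^+G\,t^{-\lambda}$. The map $\mu$ is equivariant for both actions. The quotients \[ Y = \mathbf{Y}/L^+G, \qquad Y' = L^+G \backslash \mathbf{Y} \] are equivariant towers of bundles of partial flag varieties. In particular they are smooth and connected, and they carry equivariant ample line bundles. The pullback to $\mathbf{Y}$ of the tangent bundle of $Y'$ descends to an $L^+G$-equivariant vector bundle $\sT$ on $Y$.

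For a parahoric $K = K_v$, let $W(K)$ be the Weyl group of its reductive quotient. It is the stabilizer of $v$ in the affine Weyl group. Choose representatives for $W(P_i)/W(J_i)$ which include $1$, and lift them to elements of $P_i$ of the form $t^\nu \dot w$ with $\dot w \in N_G(T)(k)$. The $T$-fixed points of $Y$ are the classes $z$ of the tuples $(w_0,\dots,w_n,1)$, where each $w_i$ is one of these representatives. The image of such a tuple under $\mu$ lies in $t^{\nu(z)}N_G(T)(k)$, where $\nu(z) = w_0 \cdots w_n(\lambda)$.

We write $e_T$ for the product of the weights of a representation of $T$, taken in the symmetric algebra over $\mathbb{Q}$ of the weight lattice.

\begin{lemma} \label{character}
The varieties $Y$ and $Y'$ have the same dimension. For each $z \in Y^T$ the ratio \[ \epsilon(z) := e_T(\sT_z^\vee)/e_T(T_zY) \] is $1$ or $-1$. The elements \[ \ch_\lambda := \sum_{z \in Y^T} \epsilon(z)e^{\nu(z)} \qquad (\lambda \neq 0), \] together with $1$, span $\Z[\XX]^W$.
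\end{lemma}

\begin{proof}
Let $\Pi(K)$ be the product of the positive roots of the reductive quotient of $K$. It is nonzero, and is well-defined and $W(K)$-invariant up to sign. For parahorics $J \subset K$ we have $e_T(\Lie K/\Lie J) = \pm\Pi(K)/\Pi(J)$.

Put $u_i = w_0 \cdots w_i$ and $u_{-1} = 1$. The weights of $T_zY$ are the translates by $u_i$ of the weights of $\Lie P_i/\Lie J_i$, for $0 \leq i \leq n$. The weights of $\sT_z$ are the translates by $u_i$ of the weights of $\Lie P_{i+1}/\Lie J_i$. Since $u_i\Pi(P_i) = \pm u_{i-1}\Pi(P_i)$, we find \[ \epsilon(z) = \pm\prod_{i=0}^n \frac{u_i\Pi(P_{i+1})}{u_{i-1}\Pi(P_i)} = \pm\frac{u_n\Pi(P_{n+1})}{\Pi(P_0)} = \pm 1. \] The last equality holds because $P_0$ and $P_{n+1}$ both have reductive quotient $G$. Comparing degrees gives $\dim Y' = \dim Y$.

The element $\ch_\lambda$ is $W$-invariant, since $N_G(T)$ acts on $Y$ and on $\sT$. Choose a $W$-invariant Euclidean norm on $\XX \otimes \mathbb{R}$. The segments $u_i[v_i,v_{i+1}]$ form a path of length $|\lambda|$ from $0$ to $\nu(z)$. Thus $|\nu(z)| \leq |\lambda|$, with equality exactly when the path is straight. This means that for each $i \geq 1$ the element $w_i$ fixes $[v_i,v_{i+1}]$ pointwise, that is, $w_i = 1$. Now $W(J_0)$ is the stabilizer of $\lambda$ in $W$. Therefore \[ \ch_\lambda = \pm\sum_{\nu \in W\lambda} e^\nu + (\text{terms of smaller norm}), \] and the last assertion follows by induction on the norm.
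\end{proof}

\subsection{} \label{residues} Let $z \in Y(k)$ and let $\tilde z \in \mathbf{Y}(k)$ be a lift. Put $\gamma = \mu(\tilde z)$. The fiber $\sT_z$ is the quotient of $T_{\tilde z}\mathbf{Y}$ by the left action of $\fg[[t]]$. So $v \mapsto d\mu(v)\gamma^{-1}$ defines an $L^+G$-equivariant map from $\sT$ to the constant bundle with fiber $\fg((t))/\fg[[t]]$. Any $a \in \fg^*[[t]]$ thus gives a section \[ s_a \in \Gamma(Y,\sT^\vee), \qquad s_a(v) = \Res\,\langle a, d\mu(v)\gamma^{-1} \rangle\,dt. \] Denote its zero locus by $Z(a)$. Evaluating $s_a$ on the vectors which come from the right action, we see that $z \in Z(a)$ implies
\begin{equation} \label{integral}
\Res\,\langle a, \Ad_\gamma \eta \rangle\,dt = 0 \quad \text{for all } \eta \in \fg[[t]].
\end{equation}
For $z \in Z(a)$ we define \[ \xi(z) = \Res\,\langle a, \gamma'\gamma^{-1} \rangle\,dt \in k, \qquad \gamma' = d\gamma/dt. \] Changing the lift replaces $\gamma$ by $\gamma h$ with $h \in G(k[[t]])$, and this adds $\Ad_\gamma(h'h^{-1})$ to $\gamma'\gamma^{-1}$. Hence $\xi(z)$ is well-defined, by (\ref{integral}). For $\beta \in k$ put $Z_\beta(a) = \xi^{-1}(\beta)$.

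\begin{proposition} \label{count}
The function $\xi$ is locally constant on $Z(a)$. If $\chi \in \ft^*$ lies in the orbit closure of $a(0)$, then \[ n(Z_\beta(a)) = \sum_{z \in Y^T,\ \chi(d\nu(z)) = \beta} \epsilon(z). \]
\end{proposition}

\begin{proof}
We first determine the possible values of $\xi$. Let $z \in Z(a)$. By the Cartan decomposition, we can choose the lift so that $\gamma = ht^\nu$ with $h \in G(k[[t]])$. Here $\nu$ lies in a finite set depending only on $Y$. Put $\psi = a(0) \circ \Ad_{h(0)}$. Since $\gamma'\gamma^{-1} = h'h^{-1} + t^{-1}\Ad_h(d\nu)$, we have $\xi(z) = \psi(d\nu)$.

If $\alpha$ is a root with $\langle \alpha,\nu \rangle < 0$, apply (\ref{integral}) to $\eta \in t^{-1-\langle \alpha,\nu \rangle}\fg_\alpha$. This shows that $\psi$ vanishes on $\fg_\alpha$. So one of the cocharacters $\pm\nu$ contracts $\psi$ to its component $\psi_0 \in (\Lie M)^*$, where $M$ is the Levi subgroup centralizing the cocharacter $\nu$. By Lemma \ref{semisimple} for $M$, the closure of $M\psi_0$ contains some $\chi' \in \ft^*$. Since $d\nu$ is fixed by $M$, \[ \xi(z) = \psi(d\nu) = \psi_0(d\nu) = \chi'(d\nu). \] Lemma \ref{semisimple} for $G$ gives $\chi' \in W\chi$. So $\xi(z)$ lies in a finite set which depends only on $Y$ and $\chi$.

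Now we let $a$ vary. The poles of $\gamma$ are bounded, so $s_a$ and $\xi$ depend only on $a$ modulo a fixed power $t^j$ with $j \geq 1$. Let $R$ be the variety of elements of $\fg^*[t]/t^j$ whose constant term lies in $\overline{Ga(0)}$. It is connected, and it contains both $a$ and the constant $\chi$. Let $\mathcal{Z} \subset Y \times R$ be the zero locus of the universal section. Since $\mathbf{Y} \to Y$ has Zariski local sections, $\xi$ is a regular function on $\mathcal{Z}_{\mathrm{red}}$. For every element of $R$, the orbit closure of its constant term meets $\ft^*$ in $W\chi$. So $\xi$ takes finitely many values on $\mathcal{Z}$, and hence is locally constant.

The component of the universal localized Euler class on $\{\xi = \beta\}$ gives a class in $H^{2\dim Y}(Y \times R,\Z_\ell(\dim Y))$. Its degree on the fibers over $R$ is constant, because $R$ is connected. Therefore $n(Z_\beta(a)) = n(Z_\beta(\chi))$.

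The section $s_\chi$ is $T$-invariant. It vanishes at every $z \in Y^T$, since the weights of $\sT_z^\vee$ are nonzero. At such a point we can take $\gamma \in t^{\nu(z)}N_G(T)(k)$, which gives $\xi(z) = \chi(d\nu(z))$. Consider the component on $Z_\beta(\chi)$ of the $T$-equivariant localized Euler class of $s_\chi$, as an equivariant class on $Y$. It restricts to $e_T(\sT_z^\vee)$ at the fixed points in $Z_\beta(\chi)$, and to zero at the others. The localization formula (see for example \cite{EG}) now gives the result.
\end{proof}

\begin{corollary} \label{exists}
If $a(0)$ is not nilpotent, then there are a nonzero $\lambda \in \XX$ and a nonzero $\beta \in k$ such that $n(Z_\beta(a)) \neq 0$ in $\Lambda$.
\end{corollary}

\begin{proof}
Choose $\chi$ as in Proposition \ref{count}. It is nonzero, so $\Gamma = \{\chi(d\nu) : \nu \in \XX\}$ is a nonzero finitely generated subgroup of $k$. Either $\Gamma$ is free, or it is killed by the prime $p \neq \ell$. In both cases it has a nontrivial character with values in $\overline{\Lambda}^\times$. Composing with $\XX \to \Gamma$, we get a point $\tau \neq 1$ of the torus $\Hom(\XX,\overline{\Lambda}^\times)$.

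Suppose that the assertion fails. Then Proposition \ref{count} gives $\ch_\lambda(\tau) = n(Z_0(a)) = \ch_\lambda(1)$ for every nonzero $\lambda$. By Lemma \ref{character}, each $W$-invariant function on the torus takes the same value at $\tau$ and at $1$. The invariants of a finite group separate its orbits, so $\tau = 1$. This is a contradiction.
\end{proof}

\section{Hecke functors and nilpotency} \label{mainsec}

\subsection{} Let $\sB = \Bun_{\sG}$, with $\sG$ as in \ref{setup}. This is a smooth Artin stack \cite{H}, and \[ T^*_E\sB = \Gamma(X,(\Lie \sG)^*_E \otimes \omega_X). \] The value of a covector $A$ at a point of $C$ is an element of $\fg^*$, well-defined up to conjugation and scaling. The \emph{global nilpotent cone} $\Nilp \subset T^*\sB$ is the closed conical subset where all of these values are nilpotent. For a smooth map $u : U \to \sB$ from an affine variety, it induces a closed conical subset $\Nilp_U \subset T^*U$.

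Following \cite{AGKRRV}, we say that $\sF \in \Shv(\sB)$ has \emph{singular support in} $\Nilp$ if, for all such $u$, every constructible subobject of every perverse cohomology object of $u^*\sF$ has singular support in $\Nilp_U$. For constructible $\sF$ this is the usual condition.

Each $L^+G$-equivariant perverse sheaf $\sS$ on $\Gr$ defines a Hecke functor \[ \He_{\sS} : \Shv(\sB) \longrightarrow \Shv(\sB \times C). \] We write $\He_{\sS,x}$ for its restriction to $x \in C(k)$. Let $\sD \subset \Shv(\sB \times C)$ be the smallest full subcategory which contains all external products and is closed under shifts and colimits.

\begin{definition}
An object $\sF \in \Shv(\sB)$ is \emph{weakly Hecke-lisse} if $\He_{\sS}(\sF) \in \sD$ for all $\sS$.
\end{definition}

\begin{theorem} \label{main}
Every weakly Hecke-lisse object of $\Shv(\Bun_{\sG})$ has singular support in $\Nilp$.
\end{theorem}

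For a Hecke eigensheaf $\sF$, each $\He_{\sS}(\sF)$ is the external product of $\sF$ with a local system. So the theorem has the following consequence.

\begin{corollary}
Every Hecke eigensheaf on $\Bun_{\sG}$, with eigenvalue any $\check{G}$-local system on $C$, has singular support in $\Nilp$.
\end{corollary}

We prove the theorem after two lemmas.

\subsection{} \label{hecke} Take a point $x \in C(k)$. Shrinking $C$ preserves the weakly Hecke-lisse condition. So we may assume that $x$ is the only point of $C$ over its image in $X$, and that there is an \'etale function $t$ on $C$ with $t(x) = 0$. At a variable point $x'$ of $C$ we use $t - t(x')$ as the loop variable.

Let $\widehat{\sB} \to \sB \times C$ be the $L^+G$-torsor of trivializations of the bundle on the formal disk at the marked point. Regluing extends the right action of $L^+G$ to an action of $LG$ over $C$. Given $\lambda$ and $\mathbf{Y}$ as in \ref{bs}, define \[ \sH_C = \widehat{\sB} \times^{L^+G} Y. \] Let $\fp,\fq : \sH_C \to \sB$ send the class of $(b,\tilde z)$ to the bundles underlying $b$ and $b\mu(\tilde z)$ respectively. Together with the projection to $C$, the map $\fp$ presents $\sH_C$ as a bundle over $\sB \times C$ with fiber $Y$. In the same way, $\fq$ presents it as the associated bundle with fiber $Y'$. So the fiber $\sH$ of $\sH_C$ over $x$ is a correspondence of the kind considered in \ref{corr}.

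Let $A \in T^*_E\sB$, and choose $b \in \widehat{\sB}(k)$ over $(E,x)$. This identifies $Y$ with the fiber of $\fp : \sH \to \sB$ over $E$. It also expresses $A$ near $x$ as $a\,dt$, with $a \in \fg^*[[t]]$. The second part of the next lemma is a form of the calculation in \cite{NY}.

\begin{lemma} \label{tangent}
The bundle $T_{\fq}|_Y$ is $\sT$, and the section of its dual defined by $\fp^*A$ is $\pm s_a$. Moreover, at any $z \in Z(a)$ there is a tangent vector along the fiber of $\fq : \sH_C \to \sB$ on which $\fp^*A$ takes the value $\pm\xi(z)$.
\end{lemma}

\begin{proof}
Let $\varepsilon^2 = 0$ and $\eta \in \fg((t))$. By Serre duality, the value of $A$ on the deformation of $E$ obtained by regluing with $1 + \varepsilon\eta$ is $\Res\,\langle a,\eta \rangle\,dt$, up to a universal sign.

Lift $z$ to $\tilde z$ and put $\gamma = \mu(\tilde z)$. The fiber of $\fq : \sH \to \sB$ through $z$ is the image of $Y'$ under \[ \tilde y \longmapsto (b\gamma\mu(\tilde y)^{-1},\tilde y). \] Moving $\tilde z$ along a vector $v$ therefore reglues $E$ by $1 - \varepsilon\,d\mu(v)\gamma^{-1}$. This proves the first assertion.

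For the second, keep both $\tilde z$ and the trivialized bundle $b\gamma$ fixed, and move the marked point from $t = 0$ to $t = \varepsilon$. The image under $\fq$ does not change. The image under $\fp$ is $E$ reglued by \[ \gamma(t)\gamma(t-\varepsilon)^{-1} = 1 + \varepsilon\gamma'\gamma^{-1}. \qedhere \]
\end{proof}

\subsection{} Now let $\sF$, $u$, $f$, $y$ and $A$ be as in \ref{frames}, with $E = u(y)$, and use the notation of \ref{corr} for $\sH$. By Lemma \ref{tangent} and Proposition \ref{count}, the set $Z$ is the disjoint union of the open and closed subsets $Z_\beta(a)$.

\begin{lemma} \label{vanishing}
Suppose that $\sF$ is weakly Hecke-lisse, and let $\sF' = \fq_*\fp^*\sF$ be its transform by $\sH$. Then \[ R\Gamma(Z_\beta(a),\sN(\sF')) = 0 \quad \text{for all } \beta \neq 0. \]
\end{lemma}

\begin{proof}
We first check that $\sF'$ is weakly Hecke-lisse. By fusion, Hecke functors commute with one another, even where the two points meet (see Section 5 of \cite{MV} and Section 2 of \cite{G}). For perverse kernels $\sS$ and $\sS'$ this gives \[ \He_{\sS}(\He_{\sS',x}\sF) \cong (\He_{\sS',x} \boxtimes \mathrm{id})(\He_{\sS}\sF). \] The functor $\He_{\sS',x} \boxtimes \mathrm{id}$ preserves colimits and external products, so it preserves $\sD$. Thus $\He_{\sS',x}\sF$ is weakly Hecke-lisse.

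Now $\fq_*\fp^*$ is the Hecke functor at $x$ whose kernel is the direct image of the constant sheaf under $Y' \to \Gr$, $\tilde y \mapsto \mu(\tilde y)^{-1}$. This kernel is a finite iterated extension of shifts of equivariant perverse sheaves. So $\sF'$ is weakly Hecke-lisse.

Let $\mathscr{M}$ be the direct image of $\fq^*\sF'$ along the map $\sH_C \to \sB \times C$ given by $\fp$. It is the Hecke transform of $\sF'$ whose kernel comes from $Y \to \Gr$. Filtering this kernel by perverse truncations shows that $\mathscr{M} \in \sD$. Hence the base change map
\begin{equation} \label{bc}
\Phi_f(\mathscr{M}|_{U \times C})_{(y,x)} \longrightarrow \Phi_f(\mathscr{M}|_{U \times \{x\}})_y
\end{equation}
is an isomorphism. Indeed, this holds for external products by \ref{vc}(b), and both sides preserve colimits.

Put $S_C = U \times_{\sB,\fp} \sH_C$. It is proper over $U \times C$, and its fiber over $x$ is $S$. View $f$ as a function on $S_C$, and let $\sN_C = \Phi_f(\fq^*\sF')|_Y$, where the vanishing cycles are now taken on $S_C$. By \ref{vc}(a), the map (\ref{bc}) is obtained by applying $R\Gamma(Y,-)$ to the base change map \[ \sN_C \longrightarrow \sN(\sF'). \]

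Lemma \ref{tangent} shows that $(\fq,f) : S_C \to \sB \times \A^1$ is smooth at every point of $Y \setminus Z_0(a)$. So $\sN_C$ is supported on $Z_0(a)$. For $\beta \neq 0$ it therefore maps by zero to the direct summand of $\sN(\sF')$ supported on $Z_\beta(a)$. Since (\ref{bc}) is an isomorphism, this summand has no cohomology.
\end{proof}

\subsection{} It remains to pass from vanishing cycles to singular support. We use the following theorem. If $\mathscr{P}$ is a constructible complex on a smooth variety $U$ over $k$, then its singular support is the closure of the set of covectors $df_y$ such that $y \in U(k)$, the function $f$ is defined near $y$ and vanishes there, and $\Phi_f(\mathscr{P})_y \neq 0$. For finite coefficients this is Theorem 1.5 of \cite{B}. For $\ell$-adic coefficients see Sections 1.4 and 1.5 of \cite{Ba}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\sF$ be weakly Hecke-lisse. Suppose that for some smooth $u : U \to \sB$, a constructible subobject $\mathscr{P}$ of a perverse cohomology object of $u^*\sF$ has singular support not contained in $\Nilp_U$. By the theorem just quoted, after shrinking $U$ we can find a function $f$ such that $\Phi_f(\mathscr{P}) \neq 0$ and the graph of $df$ does not meet $\Nilp_U$.

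By \ref{vc}(d), some perverse cohomology object of $\Phi_f(u^*\sF)$ is nonzero. The perverse and ordinary t-structures differ by a bounded amount, so some ordinary cohomology object is nonzero as well. It is the union of its constructible subsheaves, and therefore has a nonzero stalk at some $y \in U(k)$. We are now in the situation of \ref{frames}, and $df_y = u^*A$ with $A \notin \Nilp$.

Choose $x \in C(k)$ at which the value of $A$ is not nilpotent, and write $A = a\,dt$ as in \ref{hecke}. Corollary \ref{exists} provides $\lambda$ and $\beta \neq 0$ such that $n(Z_\beta(a)) \neq 0$ in $\Lambda$. Form $\sH$ and $\sF' = \fq_*\fp^*\sF$ for this $\lambda$. Changing the sign of a section does not affect its localized Euler class, so Corollary \ref{nonvanishing} and Lemma \ref{tangent} give \[ R\Gamma(Z_\beta(a),\sN(\sF')) \neq 0. \] This contradicts Lemma \ref{vanishing}.
\end{proof}

\end{document}
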